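\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\os}{\omega_{\mathrm{st}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[Moser's trick for PL symplectic manifolds]{A quantitative Moser trick for piecewise linear symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed symplectic manifold has a canonical piecewise linear (PL) model with PL Darboux charts. The model is identified with the manifold by a bi-Lipschitz triangulation which is smooth and preserves the symplectic form on every open simplex; smoothness up to the boundaries of the simplices is not obtained. We also show that every isotropic immersion of a closed manifold into $\R^{2n}$, and every symplectomorphism of a flat torus, is a $C^1$-limit of PL maps of the same kind. Finally, we prove Moser's stability theorem for PL symplectic forms with Darboux charts, and we disprove the PL Darboux conjecture in every dimension $2n\geq4$. The positive results rest on a Moser argument, with explicit constants, for discontinuous forms.
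\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
\subsection{Motivation}
The local theory of symplectic manifolds, including the theorems of Darboux and Weinstein, can be derived from an argument that J.~Moser published in 1965 \cite{Mos}. Its basic consequence is the stability theorem.

\begin{theorem}
If $\omega_t$, $t\in[0,1]$, is a smooth path of cohomologous symplectic forms on a closed manifold, then $\varphi^*\omega_0=\omega_1$ for some diffeomorphism $\varphi$ isotopic to the identity.
\end{theorem}

Following a proposal of Eliashberg, Bertelson and Distexhe \cite{BD} studied symplectic forms that are constant on each simplex of a triangulation. For such forms Moser's vector field jumps across the faces, and the usual argument does not produce a flow. This obstacle is singled out in \cite{BD,Rol1,JR}, and the following basic questions have remained open.
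\begin{enumerate}
\item[(Q1)] Can the Darboux atlas of a smooth symplectic manifold be replaced by a PL one? In particular, do the piecewise constant approximations of a smooth symplectic form have PL Darboux charts?
\item[(Q2)] Can Lagrangian submanifolds and symplectomorphisms be approximated by PL ones in the $C^1$ sense?
\item[(Q3)] Does every PL symplectic manifold have PL Darboux charts?
\end{enumerate}
In this paper we make Moser's argument work for discontinuous forms. We answer (Q1) positively for closed manifolds, (Q2) positively for closed Lagrangians in $\R^{2n}$ and for symplectomorphisms of flat tori, and (Q3) negatively.

\subsection{Setting and main results}
Let $K$ be a finite simplicial complex in a Euclidean space, and give $|K|$ the Euclidean distance. A \emph{Whitney form} on $K$ is a family of smooth forms on the closed simplices which is compatible with restriction to faces. Let $Z(K)$ be the finite-dimensional space of Whitney $2$-forms that are constant on each simplex. Integration over triangles identifies $Z(K)$ with the space of real simplicial $2$-cocycles; see Section~\ref{s:cochains}.

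Suppose that $|K|$ is a closed PL $2n$-manifold. As in \cite{BD}, a form $\Omega\in Z(K)$ is \emph{PL symplectic} if it is nondegenerate on each $2n$-simplex and $\Omega^n$ defines an orientation of $|K|$. We call $\Omega$ a \emph{Darboux form} if every point has a neighborhood with a PL homeomorphism $\chi$ onto an open subset of $\R^{2n}$ such that $\chi^*\os=\Omega$. Here $\os=\sum dx_i\wedge dy_i$.

Let $(M,\omega)$ be a closed symplectic $2n$-manifold, embedded in some $\R^D$. A \emph{Whitehead triangulation} is a homeomorphism $h:|K|\to M$ which embeds each closed simplex smoothly. For a vector-valued map $f$ on $|K|$ put
\[
\|f\|:=\sup|f|+\Lip f .
\]
On piecewise smooth maps this is equivalent to the simplexwise $C^1$-norm used in \cite{Rol1}. Let $K_N$ be the $N$-th edgewise subdivision of $K$, recalled in Section~\ref{s:edgewise}. Let $\omega_N\in Z(K_N)$ be the form that has the same integral as $h^*\omega$ over each triangle of $K_N$.

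\begin{theorem}\label{t:model}
Let $h:|K|\to M$ be a Whitehead triangulation of a closed symplectic manifold. There is a constant $C$ such that the following holds for all sufficiently large $N$.
\begin{enumerate}
\item The form $\omega_N$ is a Darboux form.
\item There is a bi-Lipschitz homeomorphism $H:|K|\to M$ with $\|H-h\|\leq CN^{-1/2}$ which, on every open simplex of $K_N$ of every dimension, is a smooth embedding and satisfies $H^*\omega=\omega_N$.
\item Up to PL symplectomorphism, $(|K|,\omega_N)$ depends only on $(M,\omega)$.
\end{enumerate}
\end{theorem}

In particular, $M$ has an atlas of bi-Lipschitz Darboux charts whose transition maps are PL symplectomorphisms. The proof occupies Sections~\ref{s:charts} and~\ref{s:model}.

\begin{remark}\label{r:gap}
Bertelson and Distexhe also ask for a symplectic triangulation that is smooth on every \emph{closed} simplex. We do not settle that stronger question. Our map $H$ is smooth on each open simplex, with bounded derivative and bounded inverse derivative, but we do not prove that the derivative extends continuously to the boundary of the simplex.
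\end{remark}

The next result, proved in Section~\ref{s:approx}, concerns (Q2).

\begin{theorem}\label{t:approx}
\leavevmode
\begin{enumerate}
\item Let $L$ be a closed manifold of any dimension, with a Whitehead triangulation. Every smooth isotropic immersion (resp.\ embedding) $L\to\R^{2n}$ is a $C^1$-limit of PL isotropic immersions (resp.\ embeddings).
\item For any lattice $\Gamma\subset\R^{2n}$, every symplectomorphism of $(\R^{2n}/\Gamma,\os)$ is a $C^1$-limit of PL symplectomorphisms.
\end{enumerate}
\end{theorem}

Here a PL immersion is a locally injective PL map. The uniqueness in Theorem~\ref{t:model} comes from the following PL stability theorem, proved in Section~\ref{s:stability}.

\begin{theorem}\label{t:moser}
Let $|K|$ be a closed PL $2n$-manifold and $A\subset K$ a possibly empty subcomplex.
\begin{enumerate}
\item The Darboux forms are an open subset of $Z(K)$.
\item Let $\Omega_t\in Z(K)$, $t\in[0,1]$, be a continuous path of Darboux forms. Suppose that each $\Omega_t-\Omega_0$ restricts to zero on $A$ and represents zero in $H^2(K,A;\R)$. Then there is a PL homeomorphism $\varphi$ of $|K|$, isotopic to the identity and fixing $A$ pointwise, with $\varphi^*\Omega_0=\Omega_1$.
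\end{enumerate}
\end{theorem}

The Darboux property is not automatic, even for generic forms. We prove this in Section~\ref{s:failure}.

\begin{theorem}\label{t:failure}
For every $n\geq2$ there are a closed PL $2n$-manifold $|K|$ and a nonempty open subset of $Z(K)$ consisting of PL symplectic forms that are not Darboux forms.
\end{theorem}

\subsection{Relation to previous work}
The closest work is \cite{BD}. Its authors triangulate volume forms, and hence symplectic surfaces and their products. In general dimension they construct piecewise constant approximations of the kind used here, and leave open whether these have Darboux charts. Rollin \cite{Rol1} points out that the triangulation problem is open even for $\mathbb{CP}^n$, $n\geq2$. The PL Darboux theorem is listed as a conjecture in \cite{Rol2,JR}, for the definition recalled above. The possibility that it fails is raised in \cite{BD}.

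Theorem~\ref{t:approx}(1) was known for the $2$-torus. Jauberteau, Rollin and Tapie \cite{JRT} obtained $C^0$-approximations, and Rollin \cite{Rol1} obtained $C^1$-approximations. A second proof, by Etourneau, is reported in \cite{JR}. Gratza \cite{Gra} approximated compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ by PL symplectic maps in the $C^0$ sense. The lack of a general construction of PL symplectomorphisms of the $4$-torus is discussed in \cite{Rol2}.

\subsection{Features of the proof}
Our estimates have a parallel in the work of Yamamoto \cite{Yam} on the radius of Weinstein's neighborhood. There, each step of Moser's construction carries an explicit, scale-invariant estimate, and Lindel\"of's form of the Picard iteration gives the flow for a prescribed time on a region of prescribed size. Following that paper, we make our basic constants explicit. We work on balls comparable to a simplex of $K_N$. Uniformity is essential, since the construction is repeated on about $N^{2n}$ balls. Our vector fields have no Lipschitz constant, but they can be arranged to have one after integration along curves, and this suffices for the iteration. The resulting threshold depends only on the dimension and on the \emph{number} of hyperplanes of discontinuity, not on their position.

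Several other ingredients are classical. Splitting an error into decomposable terms and removing them one at a time goes back to Nash and Gromov \cite{Gro}. Contraction arguments for differential equations with transverse discontinuities appear in Bressan's work \cite{Bre}. The primitive in Lemma~\ref{l:split} is a version of Dupont's homotopy \cite{Dup}. Smoothing symplectic maps through generating functions is a device used by Zehnder \cite{Zeh}. We prove each of these in the form we need.

\section{Strategy of the proof and outline of the paper}\label{s:strategy}
\subsection{Strategy of the proof}
We wish to identify two nearby cohomologous forms that are smooth on the simplices of one triangulation.

\smallskip\noindent\textbf{Step 1.}
We write their difference as a sum of terms $du\wedge dv$, where $u$ has small support, $v$ is PL, and both have small Lipschitz constants. It is then enough to compare $\Omega$ with $\Omega'=\Omega+du\wedge dv$.

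\smallskip\noindent\textbf{Step 2.}
Suppose that a function $\tau$ has a well-behaved Hamiltonian flow for $\Omega$. Moving each point $z$ along this flow for the time $u(z)$ pulls $\Omega$ back to $\Omega+du\wedge d\tau$. If $\Omega$ is piecewise constant and $u,\tau$ are PL, the trajectories are broken lines and the resulting map is PL.

\smallskip\noindent\textbf{Step 3.}
We compose these maps. They fall into a bounded number of families with disjoint supports, so the composition remains close to the identity.

\smallskip\noindent\textbf{Step 4.}
When one of the forms comes from a smooth manifold, we smooth the resulting map on the open simplices, in order of increasing dimension.

\subsection{Resolution}
The difficulty lies in Step 2. The obvious choice $\tau=v$ fails, because its Hamiltonian vector field may be tangent to a face or turn around it. We choose instead a linear function $\ell$ of norm one whose Hamiltonian direction is transverse to all the hyperplanes of discontinuity, and use the identity
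\begin{equation}\label{e:trick}
\Omega+du\wedge d(\ell+v)=\Omega'+du\wedge d\ell .
\end{equation}
Step 2 applies to the pair $(\Omega,\ell+v)$ and to the pair $(\Omega',\ell)$. Thus $\Omega$ and $\Omega'$ are equivalent to a common form. The maps obtained have new faces of non-smoothness, but the intermediate \emph{forms} do not. Hence the transversality problem does not become harder as the construction is repeated.

\subsection{Outline of the paper}
Section~\ref{s:flow} treats a single term $du\wedge dv$, and Section~\ref{s:stability} deduces the stability theorem. Sections~\ref{s:charts} and~\ref{s:model} construct the PL model. Section~\ref{s:approx} contains the approximation theorem and Section~\ref{s:failure} the counterexample. The appendices contain the lemma on differential equations and the smoothing lemma.

\section{Existence of the flow for a decomposable perturbation}\label{s:flow}
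\subsection{Conventions}
Let $B_r\subset\R^{2n}$ be the open ball of radius $r$ about $0$. Forms are measured in the operator norm. We use three standard facts.
\begin{enumerate}
\item[(L1)] A continuous map on a convex set which is $a$-Lipschitz on each member of a finite closed cover is $a$-Lipschitz.
\item[(L2)] If $\Lip(f-\id)\leq a<1$, then $f$ is bi-Lipschitz. If $f$ is defined on $B_r$, its image contains the ball of radius $(1-a)r$ about $f(0)$. The quantity $\Lambda(f):=1+\Lip(f-\id)$ satisfies $\Lambda(f\circ g)\leq\Lambda(f)\Lambda(g)$ and $\Lambda(f^{-1})\leq(1-a)^{-1}$.
\item[(L3)] Bounded measurable forms pull back functorially under bi-Lipschitz homeomorphisms. Forms that are closed in the sense of distributions remain closed, as one sees by mollifying the form and then the map. A closed Whitney form, read in a PL chart, is closed in this sense by Stokes' theorem.
\end{enumerate}
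Identities between measurable forms are meant almost everywhere. For PL maps and piecewise constant forms, they hold on every simplex of a suitable subdivision, by restriction to faces.

If $\mathcal H$ is a finite set of affine hyperplanes, its \emph{cells} are the components of $B_4\setminus\bigcup\mathcal H$. They are convex. A continuous function \emph{has at most $k$ pieces} if it agrees at each point with one of $k$ given affine functions. Such a function is affine on the cells of a set of at most $k^2$ hyperplanes.

\begin{definition}
A bounded closed $2$-form $\Omega$ on $B_4$ is \emph{$(\mathcal H,\delta)$-admissible} if $|\Omega-\os|\leq\delta$ and $\Omega$ is $\delta$-Lipschitz on each cell of $\mathcal H$.
\end{definition}

\subsection{The basic estimate}
\begin{proposition}\label{p:step}
Let $\mathcal H$ consist of at most $m$ hyperplanes, where $m\geq1$, and let
\[
0<\delta\leq\frac{1}{10^4m^2n}.
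\]
Let $u,v$ be $\delta$-Lipschitz functions on $B_4$ such that $u$ vanishes outside $B_1$ and $v$ is affine on each cell. Suppose that $\Omega$ and $\Omega'=\Omega+du\wedge dv$ are $(\mathcal H,\delta)$-admissible. Then there is a homeomorphism $\varphi$ of $B_4$, fixing every zero of $u$, with
\[
\varphi^*\Omega=\Omega'\quad\text{and}\quad\Lip(\varphi-\id)\leq2000\,m^2n\,\delta .
\]
If $\Omega$ and $\Omega'$ are constant on each cell and $u$ is PL, then $\varphi$ is PL.
\end{proposition}

\begin{proof}
Put $\theta:=1/(4mn)$, and let $V_k$ be the volume of the unit ball in $\R^k$. Inscribing a double cone gives $V_{2n}\geq V_{2n-1}/n$. For a unit vector $\nu$, the set $\{z\in B_1:|\langle\nu,z\rangle|<\theta\}$ therefore has volume at most $2\theta V_{2n-1}\leq V_{2n}/(2m)$. So $m$ such sets cannot cover $B_1$. Normalizing a point outside them, we find a unit vector $e$ with $|\langle\nu,e\rangle|\geq\theta$ for all unit normals $\nu$ of $\mathcal H$. Put $\ell:=\os(e,\cdot\,)$.

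Let $\tau:=\ell+v$, and define $X$ on each cell by $\iota_X\Omega=d\tau$. Then
\[
\iota_{X-e}\Omega=dv-\iota_e(\Omega-\os),
\]
so $|X-e|\leq2\delta/(1-\delta)\leq3\delta$. Since $d\tau$ is constant on a cell, $X$ has Lipschitz constant at most $\delta(1+3\delta)/(1-\delta)\leq3\delta$ there. We apply Proposition~\ref{p:ode} with $\eta=3\delta$, so that $q=108\,m^2n\delta\leq0.0108$. On the cylinder
\[
Q:=\{y+te: y\perp e,\ |y|<2,\ |t|<2\}
\]
it gives a map $\Psi:Q\to B_4$ with
\[
\Psi(0)=0,\qquad\Lip(\Psi-\id)\leq2q,\qquad\partial_t\Psi=X\circ\Psi .
\]
By (L2), $\Psi(Q)$ contains $B_{3/2}$.

Put $T:=\tau\circ\Psi$. Then $\iota_{\partial_t}\Psi^*\Omega=dT$, and hence $\partial_tT=0$. The form $\beta:=\Psi^*\Omega-dt\wedge dT$ is closed by (L3), and $\iota_{\partial_t}\beta=0$. Cartan's formula gives $\partial_t\beta=0$ in the sense of distributions. Thus $\beta$ is the pull-back of a bounded form in the variable $y$ alone.

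The function $\tilde u:=u\circ\Psi$ is $2\delta$-Lipschitz and has compact support in $Q$. Extend it by zero. Then $S(z):=z+\tilde u(z)e$ is a bi-Lipschitz homeomorphism of $\R^{2n}$. It is the identity outside $Q$, so it preserves $Q$. It also preserves $y$, and hence $T$ and $\beta$. Therefore
\[
S^*\Psi^*\Omega=\Psi^*\Omega+d\tilde u\wedge dT .
\]
Extend $\varphi_1:=\Psi\circ S\circ\Psi^{-1}$ by the identity outside $\Psi(Q)$. This map fixes the zeros of $u$ and satisfies
\[
\varphi_1^*\Omega=\Omega+du\wedge d(\ell+v).
\]
By (L2) and the inequality $(1-a)^{-1}\leq e^{2a}$ for $0\leq a\leq1/2$, we have $\Lambda(\varphi_1^{\pm1})\leq\exp(2q+4\delta+4q)\leq\exp(7q)$.

The same construction, with $\Omega'$ in place of $\Omega$ and with $\tau=\ell$, gives $\varphi_2$ with $\varphi_2^*\Omega'=\Omega'+du\wedge d\ell$ and the same bounds. By \eqref{e:trick}, the map $\varphi:=\varphi_1\circ\varphi_2^{-1}$ satisfies $\varphi^*\Omega=\Omega'$. Moreover,
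\[
\Lip(\varphi-\id)\leq\exp(14q)-1\leq17q\leq2000\,m^2n\,\delta .
\]
In the PL case both vector fields are constant on cells. Then the maps $\Psi$ are PL by Proposition~\ref{p:ode}, and so are all the maps built from them.
\end{proof}

\begin{corollary}\label{c:darboux}
For every $m$ there are $\delta_1,C_1>0$, depending only on $m$ and $n$, with the following property. Let $u_1,v_1,\dots,u_m,v_m$ be germs at $0\in\R^{2n}$ of PL functions with at most $m$ pieces and with Lipschitz constants at most $\delta\leq\delta_1$. Then there is a PL homeomorphism $\varphi$ of $\R^{2n}$ with $\Lip(\varphi-\id)\leq C_1\delta$ and
\[
\varphi^*\os=\os+\sum_kdu_k\wedge dv_k\quad\text{near }0 .
\]
\end{corollary}

\begin{proof}
Subtract constants so that the germs vanish at $0$, and extend them by positive homogeneity. Put $r(z):=\max\{0,1-\|z\|_{\ell^1}\}$, and replace $u_k$ by $\max\{-\delta r,\min\{u_k,\delta r\}\}$. The new function has the same germ, vanishes outside $B_1$, is $\sqrt{2n}\,\delta$-Lipschitz, and has a bounded number of pieces.

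All the functions are now affine on the cells of one set $\mathcal H$ whose size is bounded in terms of $m$ and $n$. For small $\delta_1$, the forms $\Omega_j:=\os+\sum_{k\leq j}du_k\wedge dv_k$ are $(\mathcal H,\sqrt{2n}\,\delta)$-admissible, and Proposition~\ref{p:step} gives PL maps $\varphi_j$ with $\varphi_j^*\Omega_{j-1}=\Omega_j$. Take $\varphi:=\varphi_1\circ\dots\circ\varphi_m$, extended by the identity.
\end{proof}

\section{Stability of Darboux forms}\label{s:stability}
\subsection{Piecewise constant forms and cochains}\label{s:cochains}
Denote the vertices of a complex by $p_i$ and their barycentric coordinate functions by $\lambda_i$. On a simplex with vertex $p_0$, the functions $\lambda_i$ of the other vertices are affine coordinates. So a piecewise constant $2$-form $\beta$ satisfies
\begin{equation}\label{e:star}
\beta=2\sum_{0<i<j}\Big(\int_{[p_0,p_i,p_j]}\beta\Big)\,d\lambda_i\wedge d\lambda_j
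\end{equation}
on any union of simplices containing $p_0$, the sum being over the triangles of that union. A $2$-cocycle on a simplex is determined by its values on the triangles containing $p_0$. It follows that integration is a bijection from constant $2$-forms to $2$-cocycles on each simplex, and hence from $Z(K)$ to the $2$-cocycles of $K$. Since $\int_{[p_i,p_j,p_k]}d\lambda_i\wedge d\lambda_j=1/2$, the coboundary of a $1$-cochain $a=(a_{ij})$ corresponds to
\begin{equation}\label{e:cobound}
\beta_a:=2\sum_{\text{edges }i<j}a_{ij}\,d\lambda_i\wedge d\lambda_j .
\end{equation}

\subsection{Proof of Theorem~\ref{t:moser}}
Let $\Omega\in Z(K)$ be a Darboux form. Rescaling Darboux charts, choose finitely many PL charts $\kappa$ with image $B_5$ and with $\kappa^*\os=c_\kappa\Omega$, $c_\kappa>0$, such that the sets $\kappa^{-1}(B_1)$ cover $|K|$. Take an iterated barycentric subdivision $K'$ such that the closed star of each vertex lies in one of these sets. Every edge of $K'$ not contained in $A$ has a vertex outside $A$. In each chart, all the functions $\lambda_i$ of $K'$ are affine on the cells of a fixed finite set of hyperplanes.

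We claim that for every sufficiently small $1$-cochain $a$ on $K'$ there is a PL homeomorphism $\varphi$, isotopic to the identity, with $\varphi^*\Omega=\Omega+\beta_a$, and that $\varphi$ fixes $A$ if $a$ vanishes on $A$.

To see this, add the terms of \eqref{e:cobound} one at a time. Label each edge $ij$ not contained in $A$ so that $p_i\notin A$. For the edge $ij$, use a chart $\kappa$ which maps the star of $p_i$ into $B_1$, and write
\[
2c_\kappa a_{ij}\,d\lambda_i\wedge d\lambda_j=du\wedge dv,\qquad
u=\pm|2c_\kappa a_{ij}|^{1/2}\lambda_i,\quad v=|2c_\kappa a_{ij}|^{1/2}\lambda_j .
\]
As $a\to0$, the Lipschitz constants of $u$ and $v$ tend to zero, and all partial sums, multiplied by $c_\kappa$, tend to $\os$ in the chart. The hyperplanes do not change. So Proposition~\ref{p:step} applies to each term when $a$ is small. Each resulting map extends by the identity to $|K|$. It is isotopic to the identity by linear interpolation in the chart, by (L2). It fixes $A$ when $p_i\notin A$, because then $u=0$ on $A$. The composition of these maps proves the claim.

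For (1), let $\beta\in Z(K)$ be small. By \eqref{e:star}, on the star of any vertex of $K'$ it agrees with $\beta_a$ for a small cochain $a$. By the claim, $\Omega+\beta_a$ is a Darboux form. The open stars cover $|K|$, so $\Omega+\beta$ is a Darboux form.

For (2), fix $t_0$ and apply the claim to $\Omega_{t_0}$. Using a linear right inverse of the coboundary on its image in the cochains of $(K',A)$, write $\Omega_t-\Omega_{t_0}=\beta_{a(t)}$, where $a(t)$ vanishes on $A$ and tends to $0$ as $t\to t_0$. Thus the class of $\Omega_t$, modulo PL homeomorphisms that fix $A$ and are isotopic to the identity, is locally constant in $t$. Hence it is constant. \qed

\section{Estimates on charts at the scale of the subdivision}\label{s:charts}
From here through Section~\ref{s:approx}, $N$ is large and $\varepsilon:=N^{-1/2}$. The letter $C$ and the word ``bounded'' refer to constants that depend on the fixed data, but not on $N$ or on the point or simplex considered.

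\subsection{Edgewise subdivisions}\label{s:edgewise}
Order the vertices of $K$ and identify each $k$-simplex accordingly with $\{0\leq s_1\leq\dots\leq s_k\leq1\}$. Cutting along the hyperplanes $Ns_i\in\mathbb Z$ and $N(s_i-s_j)\in\mathbb Z$ gives the simplicial subdivision $K_N$; see \cite{EG}. Each simplex of $K_N$ is a translate of $N^{-1}\sigma$, with $\sigma$ in a finite list independent of $N$. Consequently its diameter is at most $C/N$, we have $\Lip\lambda_i\leq CN$, and a set of diameter $C/N$ meets a bounded number of simplices.

If a vector-valued map $f$ is smooth on the simplices of $K$, let $f_N$ be its linear interpolation at the vertices of $K_N$. On each simplex, Taylor's formula gives
\begin{equation}\label{e:interp}
|f_N-f|\leq CN^{-2},\qquad|Df_N-Df|\leq CN^{-1}.
\end{equation}
For a Whitney form $\beta$ on $K_N$, let $|\beta|_k$ be the largest $C^k$-norm of its restrictions to the simplices, each computed in barycentric coordinates.

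Now take $h$ as in Theorem~\ref{t:model}. It is bi-Lipschitz, by (L1) applied to $h^{-1}$ in charts. On each simplex of $K_N$, the form $h^*\omega$ is within $CN^{-3}$ of a constant form in the norm $|\cdot|_3$. Passing from a closed form to the constant form with the same integrals over triangles is a bounded linear projection. Hence
\begin{equation}\label{e:error}
|\omega_N-h^*\omega|_3\leq CN^{-3}.
\end{equation}

\subsection{The charts}
Fix a finite smooth Darboux atlas of $M$. For $p\in|K|$, let $x_p$ be a translate of one of its charts such that $x_p(h(p))=0$. We can arrange that the image of $x_p$ contains a ball about $0$ of fixed radius, on which the chart and its inverse have uniformly bounded derivatives.

\begin{lemma}\label{l:chart}
There is a constant $R$ such that, with $\rho:=R/N$, every $p\in|K|$ has a PL chart $\kappa_p:U_p\to B_4$, with $\kappa_p(p)=0$, having the following properties.
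\begin{enumerate}
\item The map $\kappa_p$ is affine on each simplex of $K_N$, and $\rho\kappa_p$ is $C$-bi-Lipschitz. Every simplex containing $p$ lies in $\kappa_p^{-1}(B_{1/2})$.
\item The map $E_p:=\rho^{-1}x_p\circ h\circ\kappa_p^{-1}$ satisfies $\Lip(E_p-\id)\leq C/N$, and $|D^2E_p|\leq C/N$ on each simplex.
\item There is a set $\mathcal H_p$ of a bounded number of hyperplanes, each cell of which lies in the image of one simplex. If $\beta$ is a closed Whitney $2$-form with $|\beta|_1\leq CN^{-3}$, then $\rho^{-2}(\kappa_p)_*(h^*\omega+\beta)$ is $(\mathcal H_p,C'/N)$-admissible for a constant $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f:=x_p\circ h$. By \eqref{e:interp} and (L1), we have $\Lip(f_N\circ f^{-1}-\id)\leq C/N$ on a fixed ball about $0$. By (L2), $f_N$ is a uniformly bi-Lipschitz embedding near $p$ whose image contains a ball of fixed radius about $f_N(p)$. Let $\kappa_p:=\rho^{-1}(f_N-f_N(p))$, restricted to the preimage of $B_4$, and choose $R$ large enough for (1).

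The first estimate in (2) follows by inversion and rescaling. The second holds because $\kappa_p^{-1}$ is affine on each simplex with derivative at most $C\rho$. For (3), take the hyperplanes spanned by the images of the $(2n-1)$-simplices meeting $U_p$. We have $\rho^{-2}(\kappa_p)_*h^*\omega=E_p^*\os$, which is controlled by (2). Barycentric coordinates have bounded derivatives in the chart, so $\rho^{-2}(\kappa_p)_*\beta$ has $C^1$-norm $O(1/N)$ on each cell.
\end{proof}

\subsection{Darboux charts for \texorpdfstring{$\omega_N$}{the approximating form}}
\begin{lemma}\label{l:germ}
Let $\kappa$ be a germ at $p$ of a PL chart with $\kappa(p)=0$. Suppose that on each simplex of $K_N$ containing $p$, the map $\kappa$ is affine and $|D\kappa-D(x_p\circ h)|\leq C/N$. Then near $0$,
\[
\kappa_*\omega_N=\os+\sum_{k=1}^mdu_k\wedge dv_k,
\]
where $m$ is bounded and $u_k,v_k$ are $C\varepsilon$-Lipschitz PL functions with at most $m$ pieces.
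\end{lemma}

\begin{proof}
Extend $\kappa$ affinely to each simplex containing $p$. There is a bounded number of these simplices, and they have a common vertex. On them, $\beta:=\omega_N-\kappa^*\os$ is piecewise constant, and $|\beta|_0\leq CN^{-3}$ by \eqref{e:error} and the hypothesis. By \eqref{e:star}, $\beta$ is a sum of a bounded number of terms $c\,d\lambda_i\wedge d\lambda_j$ with $|c|\leq CN^{-3}$. Take $u=\pm|c|^{1/2}\lambda_i$ and $v=|c|^{1/2}\lambda_j$. Since $D\kappa^{-1}$ is bounded and $\Lip\lambda_i\leq CN$, these functions are $C\varepsilon$-Lipschitz in the chart.
\end{proof}

Apply this lemma to $\rho\kappa_p$, then apply Corollary~\ref{c:darboux} and rescale. For every $p$ we obtain a PL homeomorphism $\varphi_p$ of $\R^{2n}$ with
\begin{equation}\label{e:dchart}
\Lip(\varphi_p-\id)\leq C\varepsilon,\qquad(\varphi_p\circ\kappa_p)^*\os=\rho^{-2}\omega_N\ \text{ near }p .
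\end{equation}
Thus $\rho\,\varphi_p\circ\kappa_p$ is a Darboux chart near $p$. This proves Theorem~\ref{t:model}(1).

\section{Construction and uniqueness of the triangulation}\label{s:model}
\subsection{A bi-Lipschitz symplectomorphism}
\begin{lemma}\label{l:split}
For each vertex $p_j$ of $K_N$ there is a continuous function $G_j$ on its closed star, smooth on each simplex, such that
\[
\omega_N-h^*\omega=\sum_jdG_j\wedge d\lambda_j,\qquad|G_j|_2\leq CN^{-3},\qquad\Lip G_j\leq CN^{-2}.
\]
Each term of the sum, extended by zero, is a closed Whitney form.
\end{lemma}

\begin{proof}
The form $\beta:=\omega_N-h^*\omega$ is closed and has integral zero over every triangle. Work on one simplex. For its vertices $p_i,p_j$ put
\[
\alpha_i(z):=\int_0^1t\,\beta_{p_i+t(z-p_i)}(z-p_i,\cdot\,)\,dt,\qquad f_{ij}(z):=\int_{[p_j,z]}\alpha_i .
\]
Then $d\alpha_i=\beta$, and $\alpha_i$ vanishes along segments issuing from $p_i$. Hence $df_{ij}=\alpha_i-\alpha_j$. The function $f_{ij}+f_{jk}-f_{ik}$ is therefore constant. Its value at $p_k$ is $f_{ij}(p_k)=\int_{[p_i,p_j,p_k]}\beta=0$, by Stokes' theorem.

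Put $b_j:=\sum_i\lambda_if_{ij}$. Then $b_k-b_j=f_{jk}$, so $\alpha:=\alpha_j+db_j$ does not depend on $j$. The construction commutes with restriction to faces. Thus $\alpha$ is a Whitney form with $d\alpha=\beta$ and $|\alpha|_2\leq C|\beta|_3$.

On the simplices containing $p_j$, define $G_j(z):=\alpha_z(p_j-z)$. Every tangent vector $\xi$ satisfies $\xi=\sum_jd\lambda_j(\xi)(p_j-z)$, so $\alpha=\sum_jG_j\,d\lambda_j$. Together with \eqref{e:error}, this gives the identity and the bound on $|G_j|_2$. The last assertion holds because $\lambda_j$ vanishes on the link of $p_j$.

On each simplex, $G_j$ is $CN^{-2}$-Lipschitz. Let $z\in\sigma$ and $z'\in\sigma'$, where both simplices contain $p_j$. For each vertex $p_i$ of $\sigma$ outside $\sigma'$, we have $\lambda_i(z)=\lambda_i(z)-\lambda_i(z')\leq CN|z-z'|$. Transferring these weights to $p_j$ gives a point of $\sigma\cap\sigma'$ within $C|z-z'|$ of $z$. Comparing $G_j(z)$ and $G_j(z')$ with the value at this point gives the Lipschitz bound on the whole star.
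\end{proof}

\begin{proposition}\label{p:lip}
There is a bi-Lipschitz homeomorphism $H_0:|K|\to M$ with $H_0^*\omega=\omega_N$ almost everywhere and $\|H_0-h\|\leq C\varepsilon$.
\end{proposition}

\begin{proof}
Each set $U_{p_j}$ meets a bounded number of the others. So we can color the vertices with a bounded number of colors in such a way that sets of the same color are disjoint. Number the vertices $p_1,\dots,p_r$ color by color, and put
\[
\Omega_j:=h^*\omega+\sum_{i\leq j}dG_i\wedge d\lambda_i .
\]
Then $\Omega_0=h^*\omega$ and $\Omega_r=\omega_N$.

Work in the chart $\kappa:=\kappa_{p_j}$. By Lemma~\ref{l:chart}(3), the forms $\rho^{-2}\Omega_{j-1}$ and $\rho^{-2}\Omega_j$ are $(\mathcal H_{p_j},C/N)$-admissible. The function $\varepsilon^{-1}\rho^{-2}G_j$ is defined on the star of $p_j$, which lies in $B_{1/2}$. Its supremum norm and Lipschitz constant are at most $C\varepsilon$. Extend it with the same bounds by McShane's theorem and truncation. Multiply the extension by a fixed cut-off function which equals $1$ on $B_{1/2}$ and is supported in $B_1$. Call the result $u$, and put $v:=\varepsilon\lambda_j$. Since $dv=0$ off the star,
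\[
\rho^{-2}(\Omega_j-\Omega_{j-1})=du\wedge dv .
\]
Proposition~\ref{p:step} applies with $\delta=C\varepsilon$ and gives a map $\varphi$. Let $\psi_j:=\kappa^{-1}\circ\varphi\circ\kappa$, extended by the identity. Then $\psi_j^*\Omega_{j-1}=\Omega_j$. Hence $H_0:=h\circ\psi_1\circ\dots\circ\psi_r$ satisfies $H_0^*\omega=\omega_N$.

It remains to estimate $H_0-h$. With $E:=E_{p_j}$, the map
\[
E\circ\varphi-E=(\varphi-\id)+(E-\id)\circ\varphi-(E-\id)
\]
is $C\varepsilon$-Lipschitz and vanishes outside $B_1$. So $\|h\circ\psi_j-h\|\leq C\varepsilon$. The same bound holds for the composition of all $\psi_j$ of one color, since their supports are disjoint. Such a composition has bounded Lipschitz constant, because $h$ is bi-Lipschitz. Finally,
\[
\|h\circ\psi\circ\psi'-h\|\leq\|h\circ\psi-h\|\max\{1,\Lip\psi'\}+\|h\circ\psi'-h\| .
\]
Applying this once for each color completes the proof.
\end{proof}

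\subsection{Smoothness on open simplices}
We now prove Theorem~\ref{t:model}(2). For a simplex $\sigma$ of $K_N$, let $O_\sigma$ be the open star of its barycenter in the barycentric subdivision of $K_N$. This contractible open set contains the open simplex $\sigma^\circ$, and it meets $\tau^\circ$ only if $\tau\supset\sigma$. Distinct simplices of the same dimension give disjoint sets.

Fix $\sigma$ with $\dim\sigma\geq1$ and a point $p\in\sigma^\circ$. Choose $p'\in\sigma^\circ$ such that \eqref{e:dchart} holds near $p'$ and the PL map $\varphi_p\circ\kappa_p|_\sigma$ is affine near $p'$. The germ of $\varphi_p$ at $\kappa_p(p')$ is conical. Let $\hat\varphi$ be its conical extension to $\R^{2n}$, and put $\chi:=\hat\varphi\circ\kappa_p$. Then $\Lip(\hat\varphi-\id)\leq C\varepsilon$, and $\chi$ is affine on $\sigma$. Every simplex containing $\sigma$ is convex and contains $p'$, and $\omega_N$ is constant on it. Hence $\chi^*\os=\rho^{-2}\omega_N$ on all these simplices, and in particular on $O_\sigma$.

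Suppose that $H$ has the properties stated in Proposition~\ref{p:lip}. By Lemma~\ref{l:chart}(2), the map
\[
g:=\rho^{-1}x_p\circ H\circ\chi^{-1}
\]
satisfies $\Lip(g-\id)\leq C\varepsilon$ on $\chi(U_p)$. It is symplectic almost everywhere on $O:=\chi(O_\sigma)$. Take $g'$ from Proposition~\ref{p:smooth}, and replace $H$ on $O_\sigma$ by $x_p^{-1}\circ(\rho g')\circ\chi$. The new map is still a bi-Lipschitz homeomorphism pulling $\omega$ back to $\omega_N$. It differs from $H$ by at most $C\varepsilon$ in norm. Since $g'$ is a smooth symplectomorphism on $O$ and $\chi|_\sigma$ is affine, the new map restricts to a smooth embedding of $\sigma^\circ$ inducing $\omega_N|_\sigma$.

Start with $H_0$. For $k=1,\dots,2n$ in turn, make this modification simultaneously for all $k$-simplices. The $k$-th round does not change the map on the $(k-1)$-skeleton, and it preserves the estimate $\|H-h\|\leq C\varepsilon$ with a larger constant. The map obtained after $2n$ rounds has all the required properties. \qed

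\subsection{Uniqueness}
We prove Theorem~\ref{t:model}(3), writing $\omega_N(K,h)$ to show the dependence on the data.

First let $K'$ be a subdivision of $K$, possibly $K$ itself, with any ordering of its vertices. We compare $\omega_N(K,h)$ and $\omega_{N'}(K',h)$ for large $N$ and $N'$. For $p\in|K|$, let $\kappa$ be the map given, on each simplex of $K$ containing $p$, by the first-order Taylor polynomial of $x_p\circ h$ at $p$. It is a limit of rescalings of a bi-Lipschitz map, so it is injective. By invariance of domain it is a PL chart near $p$.

This chart satisfies the hypothesis of Lemma~\ref{l:germ} for both $K_N$ and $K'_{N'}$. So Corollary~\ref{c:darboux} applies at $p$ to every convex combination of the two forms, with bounds independent of $p$. On a common subdivision, these combinations are a path of cohomologous Darboux forms. By Theorem~\ref{t:moser}, the two forms are PL symplectomorphic.

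Next let $h':|K'|\to M$ be a Whitehead triangulation with $\|h'-h\|$ small, in terms of $h$ only. Let $h_s$ be the nearest-point projection of $(1-s)h+sh'$ to $M$. These maps are close to $h$ in norm, so they are uniformly bi-Lipschitz Whitehead triangulations on $K'$. The constants of Section~\ref{s:charts} can be chosen independently of $s\in[0,1]$. For large $N$, the forms $\omega_N(K',h_s)$ are therefore a continuous path of cohomologous Darboux forms, and Theorem~\ref{t:moser} applies again.

Finally we use Whitehead's theorem \cite{Whi}, \cite[Theorems 10.4 and 10.5]{Mun}. It states that, after subdivision, any two Whitehead triangulations of $M$ have arbitrarily close $C^1$-approximations by Whitehead triangulations $h_1',h_2'$ for which $(h_2')^{-1}\circ h_1'$ is a simplicial isomorphism. With corresponding orderings of the vertices, this isomorphism identifies the two forms $\omega_N$. Together with the two comparisons above, this proves the assertion. \qed

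\section{Approximation in flat symplectic manifolds}\label{s:approx}
Let $W$ be a manifold with an atlas in $\R^{2n}$ whose transition maps are translations. It carries a flat metric and a symplectic form $\omega$ induced by $\os$. The difference of two nearby points of $W$ is a well-defined vector in $\R^{2n}$.

\begin{theorem}\label{t:flat}
Let $K$ be any finite complex. Let $f:|K|\to W$ be smooth on each closed simplex and bi-Lipschitz onto its image, and suppose that $f^*\omega\in Z(K)$. Then for all large $N$ there is a PL embedding $g:|K|\to W$ with
\[
g^*\omega=f^*\omega\quad\text{and}\quad\|g-f\|\leq CN^{-1/2}.
\]
\end{theorem}

\begin{proof}
For large $N$ the interpolation $f_N$ is defined, and $\|f_N-f\|\leq C/N$ by \eqref{e:interp}. So the maps $f_N$ are uniformly bi-Lipschitz embeddings. With $F_s:=f_N+s(f-f_N)$, the homotopy formula gives
\[
f^*\omega-f_N^*\omega=d\alpha,\qquad\alpha:=\int_0^1\os(f-f_N,DF_s(\cdot))\,ds .
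\]
Let $a_{ij}$ be the integral of $\alpha$ over the edge $[p_i,p_j]$ of $K_N$. Then $|a_{ij}|\leq CN^{-3}$. Both $f^*\omega$ and $f_N^*\omega$ lie in $Z(K_N)$, so Stokes' theorem and Section~\ref{s:cochains} give $f^*\omega-f_N^*\omega=\beta_a$.

We extend the functions $\lambda_i$ to $W$. For a large constant $c$, define on a fixed flat ball about $f_N(p_i)$
\[
\tilde\lambda_i(z):=\max\Big\{0,\ \max_y\big(\lambda_i(y)-cN\|z-f_N(y)\|_{\ell^1}\big)\Big\},
\]
where $y$ ranges over the closed star of $p_i$. This function is $CN$-Lipschitz and is supported within distance $C/N$ of $f_N(p_i)$. Extend it by zero. If $c$ is large, then $\lambda_i\circ f_N^{-1}$ is $cN$-Lipschitz on the image of $f_N$, and hence $\tilde\lambda_i\circ f_N=\lambda_i$.

When $y$ ranges over a single simplex, the region below the graph of the inner maximum is a convex polyhedron generated by at most $2n+1$ points and $4n$ rays. It therefore has a bounded number of facets. So $\tilde\lambda_i$ is PL, with a bounded number of pieces. Put
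\[
\Omega:=\omega+2\sum_{\text{edges }i<j}a_{ij}\,d\tilde\lambda_i\wedge d\tilde\lambda_j .
\]
Then $f_N^*\Omega=f_N^*\omega+\beta_a=f^*\omega$.

We pass from $\omega$ to $\Omega$ one edge at a time. Choose $\rho=R/N$, with $R$ fixed, so that $\tilde\lambda_i$ is supported in the ball of radius $\rho$ about $f_N(p_i)$. For the edge $ij$, use the chart $z\mapsto\rho^{-1}(z-f_N(p_i))$ with image $B_4$. Since $f_N$ is uniformly bi-Lipschitz, only a bounded number of the $\tilde\lambda_k$ are nonzero there. So all partial sums, multiplied by $\rho^{-2}$, are constant on the cells of a bounded number of hyperplanes and are within $C/N$ of $\os$. Proposition~\ref{p:step} applies with
\[
u=2\varepsilon^{-1}\rho^{-2}a_{ij}\tilde\lambda_i,\qquad v=\varepsilon\tilde\lambda_j,\qquad\delta=C\varepsilon .
\]
As in Proposition~\ref{p:lip}, order the edges in a bounded number of families with disjoint chart domains. The composition of the resulting maps is a PL homeomorphism $\varphi$ of $W$ with $\varphi^*\omega=\Omega$ and $\|\varphi-\id\|\leq C\varepsilon$. The map $g:=\varphi\circ f_N$ has the required properties.
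\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:approx}]
For an isotropic embedding, apply Theorem~\ref{t:flat} with $W=\R^{2n}$. For an isotropic immersion $f:L\to\R^{2n}$, the map $F(x,\xi):=f(x)+\xi$ is a local diffeomorphism on a neighborhood $W$ of the zero section of the normal bundle. Use its local restrictions as the flat atlas of $W$. The zero section is an isotropic embedding of $L$ in $W$. Approximate it by Theorem~\ref{t:flat} and compose with $F$. This proves (1).

For (2), take $W=\R^{2n}/\Gamma$ and let $K$ be a triangulation of $W$ by affine simplices. An embedding of a closed connected manifold into itself is a homeomorphism, so the maps given by Theorem~\ref{t:flat} are PL symplectomorphisms.
\end{proof}

\section{Forms without Darboux charts}\label{s:failure}
Let $|K|$ be a closed PL $2n$-manifold. Let $[p_0,p_1]$ be an edge, put $w:=p_1-p_0$, and let $\mathrm{St}$ be the union of the closed simplices containing the edge. For $\Omega\in Z(K)$, define a continuous function on $\mathrm{St}$, affine on each simplex, by
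\[
T_\Omega(z):=\Omega(w,z-p_0).
\]
It vanishes on the edge. At a vertex $p_k$ of the link of the edge, its value is $2\int_{[p_0,p_1,p_k]}\Omega$.

\begin{lemma}\label{l:connected}
If $\Omega$ is a Darboux form, then $\{T_\Omega<0\}$ is connected.
\end{lemma}

\begin{proof}
Take a Darboux chart $\chi$ near the midpoint of the edge. Subdivide $K$ so that $\chi$ is affine on the simplices near that point. Choose a nearby point $p$ interior to a $1$-simplex of the subdivision which lies in the edge. Every simplex containing $p$ contains this $1$-simplex, so $D\chi(w)$ is the same nonzero vector $w'$ on all of them. From $dT_\Omega=\iota_w\Omega$ we get
\[
T_\Omega=\os\big(w',\chi-\chi(p)\big)\quad\text{near }p .
\]
Let $V$ be the preimage of a small ball about $\chi(p)$. Then $V\cap\{T_\Omega<0\}$ is the preimage of a half-ball, so it is connected. Any point of $\{T_\Omega<0\}$ can be joined to $V$ within this set by moving along the segment toward $p$.
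\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:failure}]
Write $\R^{2n}/\mathbb Z^{2n}=T^2\times T^{2n-2}$, where the first factor has coordinates $(x_1,x_2)$. Let $\Sigma\to T^2$ be a double cover branched over $(0,0)$ and $(1/2,1/2)$, and let
\[
\pi:\Sigma\times T^{2n-2}\to T^2\times T^{2n-2}
\]
be its product with the identity. Triangulate the torus by the standard subdivision of the cubical grid of mesh $1/10$ into simplices. The branch locus is a full subcomplex, so this triangulation lifts to a triangulation $K$ of $\Sigma\times T^{2n-2}$. The map $\pi$ is an orientation-preserving affine isomorphism on each $2n$-simplex. Hence $\Omega:=\pi^*\os$ is PL symplectic.

The edge leaving the origin in the positive $y_1$-direction lies in the branch locus. Let $[p_0,p_1]$ be its unique lift. Then $\mathrm{St}$ is the full preimage of the star of the edge downstairs, and $T_\Omega=-\frac1{10}x_1\circ\pi$. The cover is trivial over the region $\{0<x_1\leq1/10,\ |x_2|\leq1/10\}$. So $\{T_\Omega<0\}$ consists of two separate copies of a nonempty set. By Lemma~\ref{l:connected}, $\Omega$ is not a Darboux form.

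For any $\Omega'\in Z(K)$, the set $\{T_{\Omega'}<0\}$ deformation retracts onto the subcomplex of $\mathrm{St}$ spanned by the vertices at which $T_{\Omega'}$ is negative. Its connectedness therefore depends only on this set of vertices. Adding $s\,d\lambda_0\wedge d\lambda_1$ to $\Omega$ increases the value at every vertex of the link by $s$. For small $s>0$, the negative vertices are unchanged and all the other vertices of the link are positive. These strict inequalities, and the property of being PL symplectic, persist on a neighborhood of $\Omega+s\,d\lambda_0\wedge d\lambda_1$ in $Z(K)$. No form in that neighborhood is a Darboux form.
\end{proof}

\appendix
\section{The Picard--Lindel\"of iteration for a discontinuous vector field}
The following proposition plays the role that Lindel\"of's lemma has in \cite{Yam}. The number $q$ takes the place of the Lipschitz constant.

\begin{proposition}\label{p:ode}
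Let $m\geq1$, $0<\theta\leq1/4$ and $\eta>0$, and suppose that $q:=9m\eta/\theta\leq1/10$. Let $\mathcal H$ consist of at most $m$ hyperplanes, and let $e$ be a unit vector with $|\langle\nu,e\rangle|\geq\theta$ for all their unit normals $\nu$. Let $X$ be a vector field on the union of the cells which satisfies $|X-e|\leq\eta$ and is $\eta$-Lipschitz on each cell. Put $Q:=\{y+te:y\perp e,\ |y|<2,\ |t|<2\}$. Then there is a map $\Psi:Q\to B_4$ with
\[
\Psi(0)=0,\qquad\Lip(\Psi-\id)\leq2q,\qquad\partial_t\Psi=X\circ\Psi\ \text{ almost everywhere}.
\]
If $X$ is constant on each cell, then $\Psi$ is PL.
\end{proposition}

\begin{proof}
Note that $\eta\leq\theta/90$ and $\eta\leq q/36$. For $y\perp e$ with $|y|<2$, let $\mathcal C_y$ be the set of Lipschitz curves $\gamma$ on $[-2,2]$ with $\gamma(0)=y$ and $|\dot\gamma-e|\leq\eta$. It is complete in the uniform metric, and its curves stay in $B_3$. Along such a curve, the signed distance to a hyperplane of $\mathcal H$ is monotone, with speed at least $\theta/2$. So the curve meets each hyperplane at most once, and
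\[
(P\gamma)(t):=y+\int_0^tX(\gamma(s))\,ds
\]
defines a map $P:\mathcal C_y\to\mathcal C_y$.

Take $\gamma\in\mathcal C_y$ and $\gamma'\in\mathcal C_{y'}$, and put $d:=\sup|\gamma-\gamma'|$. If $\gamma(s)$ and $\gamma'(s)$ lie in the same cell, the values of $X$ there differ by at most $\eta d$. Otherwise $\gamma(s)$ is within distance $d$ of a hyperplane. This happens on a set of times of measure at most $4md/\theta$, and there the values differ by at most $2\eta$. Therefore
\begin{equation}\label{e:integrated}
\int_{-2}^2|X(\gamma(s))-X(\gamma'(s))|\,ds\leq4\eta d+\frac{8m\eta}{\theta}d\leq qd .
\end{equation}
So $P$ is a contraction. Let $\gamma_y$ be its fixed point, and put $\Psi(y+te):=\gamma_y(t)$.

Applying \eqref{e:integrated} to $\gamma_y$ and $\gamma_{y'}$ gives $d\leq|y-y'|+qd$, and hence
\[
|\gamma_y(t)-\gamma_{y'}(t)-(y-y')|\leq\frac{q}{1-q}|y-y'| .
\]
In the variable $t$, the map $\Psi-\id$ is $\eta$-Lipschitz. Thus $\Lip(\Psi-\id)\leq q/(1-q)+\eta\leq2q$.

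Suppose that $X$ is constant on cells. Take a sequence of $k+1\leq m+1$ cells, with values $X_0,\dots,X_k$ of $X$. Let $\Pi_0,\dots,\Pi_k$ be the closures of the corresponding components of $\R^{2n}\setminus\bigcup\mathcal H$. Consider the linear conditions
\[
z_0=y,\quad z_{i+1}=z_i+t_iX_i,\quad z_i,z_{i+1}\in\Pi_i,\quad t_i\geq0,\quad\sum_it_i=t .
\]
For $y+te\in Q$ with $t\geq0$, the curve $\gamma_y|_{[0,t]}$ satisfies them for some sequence of cells. Conversely, any solution is a broken line transverse to the hyperplanes, and so it is an integral curve of $X$. By \eqref{e:integrated} on $[0,t]$, it coincides with $\gamma_y$, so that $z_{k+1}=\Psi(y+te)$. The case $t\leq0$ is symmetric. A projection of a convex polyhedron is a convex polyhedron. Hence the graph of the continuous map $\Psi$ is the part over $Q$ of a finite union of convex polyhedra, and $\Psi$ is PL.
\end{proof}

\section{Smoothing a Lipschitz symplectic map on an open set}
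\begin{proposition}\label{p:smooth}
Let $V\subset\R^{2n}$ and let $g:V\to\R^{2n}$ satisfy $\Lip(g-\id)\leq a$, where $0<a\leq1/30$. Let $O\subset V$ be a bounded simply connected open set on which $g^*\os=\os$ almost everywhere. Then there is a map $g':V\to\R^{2n}$ with $\Lip(g'-\id)\leq8a$ which equals $g$ outside $O$ and restricts to a smooth symplectomorphism from $O$ onto $g(O)$.
\end{proposition}

\begin{proof}
By Kirszbraun's theorem we may assume $V=\R^{2n}$. Put $\mu:=(\id+g)/2$ and $w:=(g-\id)\circ\mu^{-1}$. Then $\Lip w\leq2a$, and
\[
\mu^{-1}=\id-\tfrac12w,\qquad g=(\id+\tfrac12w)\circ(\id-\tfrac12w)^{-1}.
\]
Every Lipschitz vector field $w$ satisfies
\begin{equation}\label{e:cayley}
(\id+\tfrac12w)^*\os-(\id-\tfrac12w)^*\os=d(\iota_w\os).
\end{equation}
So $\iota_w\os$ is closed on the simply connected set $O':=\mu(O)$. There it equals $dF$ for a function $F$ of class $C^{1,1}_{\mathrm{loc}}$ with $|D^2F|\leq2a$.

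Let $(\zeta_i)$ be a locally finite smooth partition of unity on $O'$ with compact supports. Let $F_i$ be a mollification of $F$ near the support of $\zeta_i$, and put $F':=\sum\zeta_iF_i$. Since $\sum\zeta_i=1$,
\[
|D^2F'|\leq\sum_i\zeta_i|D^2F_i|+\sum_i\Big(2|D\zeta_i|\,|D(F_i-F)|+|D^2\zeta_i|\,|F_i-F|\Big).
\]
The first sum is at most $2a$. Mollifications converge in $C^1$, so we can choose their radii so small that
\[
|D^2F'|\leq3a,\qquad|dF'-dF|\leq a\operatorname{dist}(\cdot\,,\partial O').
\]
Define $w'$ by $\iota_{w'}\os=dF'$ on $O'$ and by $w'=w$ elsewhere. Then $w'-w$ is continuous, is locally $5a$-Lipschitz on $O'$, and vanishes outside $O'$. Hence $\Lip w'\leq7a$.

Put $g':=(\id+\frac12w')\circ(\id-\frac12w')^{-1}$. Then $\Lip(g'-\id)\leq7a/(1-7a/2)\leq8a$. The homeomorphisms $\id\pm\frac12w'$ agree with $\id\pm\frac12w$ outside $O'$, so they map $O'$ onto the same sets. Thus $g'=g$ outside $O$, and $g'$ is a diffeomorphism from $O$ onto $g(O)$. It is symplectic on $O$ by \eqref{e:cayley} applied to $w'$.
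\end{proof}

\begin{thebibliography}{Rol2}
\bibitem[BD]{BD} M. Bertelson and J. Distexhe, \emph{PL approximations of symplectic manifolds}, arXiv:2112.10118.
\bibitem[Bre]{Bre} A. Bressan, \emph{Unique solutions for a class of discontinuous differential equations}, Proc. Amer. Math. Soc. \textbf{104} (1988), 772--778.
\bibitem[Dup]{Dup} J. L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976), 233--245.
\bibitem[EG]{EG} H. Edelsbrunner and D. R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. \textbf{24} (2000), 707--719.
\bibitem[Gra]{Gra} B. Gratza, \emph{Piecewise linear approximations in symplectic geometry}, Ph.D. thesis, ETH Z\"urich, 1998.
\bibitem[Gro]{Gro} M. Gromov, \emph{Partial differential relations}, Springer, Berlin, 1986.
\bibitem[JR]{JR} F. Jauberteau and Y. Rollin, \emph{Isotropic maps and moment map flow}, arXiv:2404.11347.
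\bibitem[JRT]{JRT} F. Jauberteau, Y. Rollin and S. Tapie, \emph{Discrete geometry and isotropic surfaces}, M\'em. Soc. Math. Fr. \textbf{161} (2019).
\bibitem[Mos]{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.
\bibitem[Mun]{Mun} J. R. Munkres, \emph{Elementary differential topology}, revised ed., Ann. of Math. Studies 54, Princeton Univ. Press, 1966.
\bibitem[Rol1]{Rol1} Y. Rollin, \emph{Polyhedral approximation by Lagrangian and isotropic tori}, arXiv:2012.05777.
\bibitem[Rol2]{Rol2} Y. Rollin, \emph{Symplectic maps and hyperK\"ahler moment map geometry}, arXiv:2110.02679.
\bibitem[Whi]{Whi} J. H. C. Whitehead, \emph{On $C^1$-complexes}, Ann. of Math. (2) \textbf{41} (1940), 809--824.
\bibitem[Yam]{Yam} H. Yamamoto, \emph{A lower bound for the radius of Weinstein's Lagrangian tubular neighborhood}, arXiv preprint, November 2025.
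\bibitem[Zeh]{Zeh} E. Zehnder, \emph{Note on smoothing symplectic and volume-preserving diffeomorphisms}, in: Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 828--854.
\end{thebibliography}
\end{document}
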